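\documentclass{amsart}
\usepackage{amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\St}{\widetilde S}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}

\begin{document}

\title[The Liouville current of an analytic surface]
{The Liouville current of an analytic surface without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A riemannian metric without conjugate points on a closed surface of genus at least two defines a geodesic current, its Liouville current. We show that, among real analytic metrics without conjugate points, this current determines the metric up to isotopy. Equivalently, so does the marked length spectrum. Neither a sign for the curvature nor the Anosov property is assumed. The proof relates dynamics to uniformization: the Birkhoff normal form of a hyperbolic closed geodesic continues analytically along a half-line, and its slope at infinity is the length of that homotopy class for the conformal metric of curvature $-1$.
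\end{abstract}

\maketitle

A riemannian metric carries a canonical measure on its space of geodesics, obtained from the Liouville measure by forgetting the time parameter. How much of the metric does this measure remember?

Let $S$ be a closed oriented surface of genus at least $2$. The question has a precise meaning as soon as the metric $m$ has no conjugate points. Each geodesic of the universal covering $\St$ then has two end points on a circle at infinity which does not depend on $m$. The measures of different metrics can therefore be compared on a single space, that of pairs of distinct points of this circle. The measure $L_m$ obtained on this space is the \emph{Liouville current} of $m$. It holds the same information as the \emph{marked length spectrum}, which assigns to $a\in\pi_1(S)$ the infimum $\ell_m(a)$ of the lengths of the closed curves representing $a$.

On hyperbolic metrics, the map $m\mapsto L_m$ is an embedding of Teichm\"uller space \cite{Bon88}, and Bonahon and S\"ozen \cite{BS} proved that it is differentiable. In variable curvature, the basic problem is whether it is still injective. Otal \cite{Ota90} and Croke \cite{Cro90} showed that it is for negatively curved metrics. Croke, Fathi and Feldman \cite{CFF} treated two metrics without conjugate points, one of which has non-positive curvature. More recently, Guillarmou, Lefeuvre and Paternain \cite{GLP} treated metrics whose geodesic flow is Anosov. For real analytic metrics, we dispense with both types of hypotheses.

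\begin{theorem}\label{thm:Main}
Let $m_1$ and $m_2$ be real analytic metrics without conjugate points on a closed oriented surface $S$ of genus at least $2$. If $L_{m_1}=L_{m_2}$, or equivalently if $\ell_{m_1}=\ell_{m_2}$, then there is an isometry $(S,m_1)\to(S,m_2)$ which is isotopic to the identity.
\end{theorem}

The difficulty is to recover the conformal structure, after which an argument of Katok \cite{Kat88} applies. In \cite{GLP} this is done with invariant distributions whose construction relies on uniform hyperbolicity. We use instead one closed geodesic at a time.

Let $a\in\pi_1(S)$ be represented by a closed geodesic which is a hyperbolic orbit of the geodesic flow. By a theorem of Moser \cite{Mos}, its Poincar\'e map takes the form $(x,y)\mapsto(\e^{-\Lambda(xy)}x,\e^{\Lambda(xy)}y)$ in suitable analytic area preserving coordinates, with $\Lambda(0)>0$. We record this \emph{Birkhoff normal form}, together with the length, in the germ
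\[
N_a(I)=\ell_m(a)+\int_0^I\Lambda(\xi)\,d\xi .
\]
Let $\widehat m$ denote the complete metric of curvature $-1$ that is conformal to $m$.

\begin{theorem}\label{thm:Slope}
Let $m$ be a real analytic metric without conjugate points on $S$, and let $a$ be represented by a hyperbolic closed orbit of its geodesic flow. Then $N_a$ extends to a real analytic function on $\left[0,\infty\right[$, and
\[
\lim_{I\to\infty}\frac{N_a(I)}{I}=\ell_{\widehat m}(a).
\]
\end{theorem}

For instance, $N_a(I)=(1+I)\,\ell_m(a)$ when $m$ is hyperbolic. Theorem~\ref{thm:Slope} appears to be new even in negative curvature. It shows that the normal forms of finitely many closed geodesics determine the conformal structure of a negatively curved analytic surface. Its proof takes place in an annular covering, and it also yields the following.

\begin{theorem}\label{thm:Open}
Let $S'$ be any connected oriented surface with non-abelian fundamental group. Two complete real analytic metrics on $S'$ with curvature $\leq-1$ and with the same marked length spectrum are conformally equivalent, by a diffeomorphism homotopic to the identity.
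\end{theorem}

Theorem~\ref{thm:Open} is false for $C^\infty$ metrics, since one can change the conformal structure inside a funnel without disturbing any closed geodesic. Analyticity is therefore essential to our method, and we do not settle the $C^\infty$ version of Theorem~\ref{thm:Main}.

Here is the plan of the proof of Theorem~\ref{thm:Slope}. The complex hyperbola $xy=I$, divided by the Poincar\'e map, is an elliptic curve. We realize half of it as a convex annulus around the closed geodesic, equipped with a complex solution of the eikonal equation, and we call this a \emph{band}. The two periods of the solution give $I$ and $N_a(I)$. Bands move in families whose periods vary analytically. The main estimate, Proposition~\ref{prop:Compact}, says that they cannot degenerate in the absence of conjugate points. Finally, a band minimizes a convex energy which, for large $I$, is asymptotic to the Dirichlet energy and so detects the conformal structure.

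Several ingredients have precedents. The complex structure that we use on complex unit vectors is that of the twistor spaces of LeBrun and Mason \cite{LM} and of Bohr, Monard and Paternain \cite{BP,BMP}. Complex solutions of the planar eikonal equation, and the variational problems attached to them, were studied by Magnanini and Talenti \cite{MT}. Lemma~\ref{lem:Deform} adapts the standard fact that lagrangian submanifolds of a holomorphic symplectic manifold have unobstructed deformations \cite{Voi}. The idea of reading a normal form from the lengths of orbits close to a homoclinic orbit comes from work on dispersing billiards by De Simoi, Kaloshin and Leguil \cite{DKL} and by Osterman \cite{Ost}. In Section~\ref{sect:Lengths} we give a version which allows homoclinic tangencies, as is necessary without the Anosov property.

\section{Geodesics and Liouville currents}\label{sect:Currents}

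Except in the proof of Theorem~\ref{thm:Open}, $S$ is a closed oriented surface of genus at least $2$, $\Gamma=\pi_1(S)$, and $m$ is a real analytic metric without conjugate points, with curvature $K$. We write $G(\St)$ for the space of ordered pairs of distinct points of $\partial_\infty\St$, and $G_m$ for the space of oriented $m$--geodesics of $\St$. The following facts are classical. The second is due to Morse \cite{Mor}, and the third comes from Green's theorem \cite{Gre} that two rays issued from the same point diverge.
\begin{enumerate}
\item[(G1)] Two distinct points of $\St$ lie on exactly one geodesic, which minimizes length.
\item[(G2)] Taking end points defines a map $\partial_m:G_m\to G(\St)$ which is continuous, proper, surjective and $\Gamma$--equivariant.
\item[(G3)] Two geodesics with distinct images and a common end point are disjoint.
\end{enumerate}

On the unit tangent bundle, let $\lambda$ and $\omega$ be the $1$--forms which measure the motion of the base point along the unit vector and along its left normal, and let $\psi$ be the connection form. Then
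\begin{equation}\label{eqn:Structure}
d\lambda=\psi\wedge\omega,\qquad d\psi=-K\,\lambda\wedge\omega .
\end{equation}
By (G1), the geodesic flow of $\St$ is free and proper, so that $G_m$ is an analytic surface. A tangent vector to $G_m$ is a normal Jacobi field, which we view as a solution $J$ of $J''+KJ=0$. The forms $\omega$ and $\psi$ give $J$ and $J'$, and $d\lambda$ descends to the area form
\begin{equation}\label{eqn:Wronskian}
d\lambda(J_1,J_2)=J_1'J_2-J_1J_2'
\end{equation}
on $G_m$. The \emph{Liouville current} $L_m$ is the image of the measure $|d\lambda|$ under $\partial_m$.

Each $a\neq1$ in $\Gamma$ has a repelling fixed point $a^-$ and an attracting fixed point $a^+$ in $\partial_\infty\St$. An \emph{axis} of $a$ is an $a$--invariant geodesic going from $a^-$ to $a^+$. The function $z\mapsto d(z,az)$ is smooth and proper on the annulus
\[
A=\St/\langle a\rangle .
\]
Its critical points are the points of the axes and, because axes minimize length, its value there is its minimum $\ell_m(a)$.

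By (G3), a geodesic crosses an axis exactly when its end points separate $a^-$ from $a^+$. The Crofton formula then shows that the intersection number of $L_m$ with $a$ is a universal multiple of $\ell_m(a)$; see \cite{CFF}. A current which is invariant under orientation reversal is determined by these intersection numbers \cite[Th\'eor\`eme~2]{Ota90}. The two hypotheses of Theorem~\ref{thm:Main} are therefore equivalent.

\begin{lemma}\label{lem:Axis}
Let $c$ be an axis of $a$. The differential of $a:G_m\to G_m$ at $c$ has positive eigenvalues, and its eigenvectors are Jacobi fields without zeros. If $1$ is not an eigenvalue, then $c$ is the only geodesic going from $a^-$ to $a^+$.
\end{lemma}

\begin{proof}
The differential sends $J$ to $J(\,\cdot\,-\ell_m(a))$. An eigenvector with one zero would have infinitely many, which is excluded. As $r\to+\infty$, the Jacobi field with $J(0)=1$ and $J(r)=0$ converges to a positive Jacobi field \cite{Hop}, whose line is invariant. This gives one positive eigenvalue, and the other is its inverse.

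Choose geodesics whose two end points lie strictly to the left of $c$ and tend to $a^-$ and $a^+$. By (G1), they are disjoint from all geodesics going from $a^-$ to $a^+$. By (G2), a subsequence converges to a geodesic $c'$, which is consequently the leftmost geodesic from $a^-$ to $a^+$. In particular $c'$ is an axis. If $c'\neq c$, these two axes bound a compact annulus in $A$. The maximum of $d(z,az)$ on this annulus is attained on the boundary or at a critical point, and so equals $\ell_m(a)$. The annulus is then filled with axes, and $c$ is not an isolated fixed point of $a$. Hence $c'=c$ if $1$ is not an eigenvalue. The same argument applies on the right.
\end{proof}

When $1$ is not an eigenvalue, we say that $a$ is \emph{non-degenerate} for $m$. This means that the corresponding closed orbit is hyperbolic. In this case, $c$ is up to orientation the only complete geodesic that stays in a compact subset of $A$.

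\section{The Moser coordinates for the space of geodesics}\label{sect:Moser}

From now until the end of Section~\ref{sect:Existence}, we fix a non-degenerate $a$, with axis $c$, and we set $\ell=\ell_m(a)$.

Moser's theorem \cite{Mos} states that an analytic area preserving map is analytically and symplectically conjugate to its Birkhoff normal form near a hyperbolic fixed point. It provides analytic coordinates $(x,y)$ identifying a neighborhood of $c$ in $G_m$ with a small square centered at $0$, such that $d\lambda=dy\wedge dx$ and
\begin{equation}\label{eqn:NormalForm}
a(x,y)=\bigl(\e^{\Lambda(I)}x,\ \e^{-\Lambda(I)}y\bigr),\qquad I=xy,
\end{equation}
with $\Lambda\geq\frac12\Lambda(0)>0$ on the square.

Let $J_-$ and $J_+$ be the Jacobi fields $\partial_x$ and $\partial_y$ along $c$. By Equation~\ref{eqn:Wronskian}, $J_+'J_--J_+J_-'=1$, so that $J_+/J_-$ is increasing. This ratio is multiplied by $\e^{2\Lambda(0)}$ under translation by $\ell$. It is therefore a diffeomorphism from $\R$ to $\left]0,\infty\right[$. Changing the signs of both coordinates if necessary, we take $J_-$ and $J_+$ positive.

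Over the square, the closed form $\lambda-y\,dx$ has an analytic primitive $r$, which is an arc length parameter on each geodesic. Thus $(x,y,r)$ are coordinates on an open subset of $T^1\St$. Since $a^*\lambda=\lambda$ and $a^*(y\,dx)=y\,dx+I\,d\Lambda$, we have
\begin{equation}\label{eqn:Time}
\lambda=dr+y\,dx,\qquad r\circ a-r=N(I)-I\Lambda(I),
\end{equation}
where $N=N_a$ is the primitive of $\Lambda$ with $N(0)=\ell$.

We take the square so small that the Jacobi fields $\partial_x$ and $\partial_y$ are positive at $r=0$ throughout. By (G2) and Lemma~\ref{lem:Axis}, there are disjoint open intervals $U^\pm\ni a^\pm$ such that the square contains $\partial_m^{-1}(U)$, where $U=U^-\times U^+$. Note that $aU^+\subset U^+$ and $a^{-1}U^-\subset U^-$.

\begin{lemma}\label{lem:Separatrix}
The geodesic $(x,0)$ ends at $a^+$, the Jacobi field $\partial_x$ is positive along all of it, and it lies to the left of $c$ exactly when $x>0$. Every geodesic of $\partial_m^{-1}(U)$ which ends at $a^+$ is of this form. The same holds for the geodesics $(0,y)$, the field $\partial_y$ and the initial point $a^-$.
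\end{lemma}

\begin{proof}
Since $a^{-j}(x,0)$ tends to $c$, the terminal point of $(x,0)$ can only be $a^+$. By (G3), the geodesics $(x,0)$ are pairwise disjoint. Their variation field $\partial_x$ consequently does not change sign, and it is positive because the zeros of a Jacobi field are simple. This also gives the position of $(x,0)$ relative to $c$. Conversely, if $\gamma\in\partial_m^{-1}(U)$ ends at $a^+$, all the $a^{-j}\gamma$ with $j\geq0$ stay in the square, and $y(\gamma)=0$ by Equation~\ref{eqn:NormalForm}. The other case is symmetric.
\end{proof}

\section{Bands}\label{sect:Bands}

Uniformize $\St$ as the strip $\{(z_1,z_2)\in\R^2;\ 0<z_2<\pi\}$, so that $a$ is the translation of $z_1$ by $\widehat\ell=\ell_{\widehat m}(a)$. Then $m=\e^{2\phi}(dz_1^2+dz_2^2)$ with $\phi$ analytic. If $\vartheta$ is the angle from $\partial_{z_1}$ to a unit vector,
\begin{gather*}
\lambda=\e^\phi(\cos\vartheta\,dz_1+\sin\vartheta\,dz_2),\qquad
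\omega=\e^\phi(-\sin\vartheta\,dz_1+\cos\vartheta\,dz_2),\\
\psi=d\vartheta-\phi_{z_2}\,dz_1+\phi_{z_1}\,dz_2 .
\end{gather*}
Extend $\phi$ holomorphically to a conjugation invariant neighborhood $A_\C$ of $A$ in $(\C/\widehat\ell\Z)\times\C$. The same formulas define holomorphic forms on $T^1_\C A=A_\C\times(\C/2\pi\Z)$, which still satisfy Equation~\ref{eqn:Structure}. Let $X$, $X^\perp$, $V$ be the holomorphic frame dual to $\lambda$, $\omega$, $\psi$. The field $X$ generates the complex geodesic flow $\varphi_T$, defined for small complex times $T$. We will be interested in the subset
\[
Z=A\times(\C/2\pi\Z)\subset T^1_\C A
\]
of complex unit vectors whose base point is real.

For $\tau>0$, consider the torus $E=\C/(\tau\Z+2\pi i\Z)$ with coordinate $w=p+iq$, and its half $E^+=\{0\leq q\leq\pi\}$. A \emph{band} is a smooth map
\[
F=(f,\theta+i\sigma):E\to Z,
\]
for some $\tau$, such that:
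\begin{enumerate}
\item[(B1)] $F(\overline w)=\overline{F(w)}$, and $f$ sends the loop $[0,\tau]$ to the homotopy class of $a$;
\item[(B2)] $F^*\omega$ and $F^*\psi$ are everywhere multiples of $dw$;
\item[(B3)] $\sigma>0$ when $0<q<\pi$.
\end{enumerate}
In particular $f$ and $\theta$ are even in $q$, whereas $\sigma$ is odd and vanishes on $\partial E^+$.

Let us put these conditions in real form. Let $\lambda_0$, $\omega_0$, $\psi_0$ be the pull backs of $\lambda$, $\omega$, $\psi$ under the real map $(f,\theta)$. Then
\begin{gather*}
F^*\lambda=\cosh\sigma\,\lambda_0+i\sinh\sigma\,\omega_0,\qquad
iF^*\omega=\sinh\sigma\,\lambda_0+i\cosh\sigma\,\omega_0,\\
F^*\psi=\psi_0+i\,d\sigma .
\end{gather*}
By (B2) and Equation~\ref{eqn:Structure}, $F^*\lambda$ is closed. Write $F^*\lambda=ds+i\,du$, where $s$ and $u$ are real functions on $\C$, respectively even and odd in $q$. If $*$ denotes the Hodge operator of $E$, with $*dp=dq$, Condition (B2) gives
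\begin{equation}\label{eqn:Frame}
\lambda_0=\frac{ds}{\cosh\sigma},\qquad
\omega_0=\frac{\sinh\sigma}{\cosh^2\sigma}\,{*ds},\qquad
\psi_0=-{*d\sigma},
\end{equation}
and consequently $du=\tanh^2\sigma\,{*ds}$. Differentiating, we obtain
\begin{equation}\label{eqn:System}
\Delta\sigma=K(f)\,\frac{\sinh\sigma}{\cosh^3\sigma}\,|\nabla s|^2,\qquad
\Div\bigl(\tanh^2\sigma\,\nabla s\bigr)=0,
\end{equation}
as well as $\Div(\coth^2\sigma\,\nabla u)=0$ in the interior of $E^+$.

The function $u$ is equal to $0$ for $q=0$, and to a constant $t$ for $q=\pi$. We call $t$ the \emph{flux} of the band, and $P=s(w+\tau)-s(w)$ its \emph{perimeter}. By Stokes's formula,
\begin{equation}\label{eqn:Energy}
Pt=\iint_{E^+}ds\wedge du=\iint_{E^+}\tanh^2\sigma\,|\nabla s|^2\,dp\,dq .
\end{equation}
This is positive since $f$ is not constant. Adding $\pi$ to $\theta$ changes the signs of $P$ and $t$, and we always normalize bands so that $P>0$ and $t>0$.

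We will twice use the classical device of axially symmetric potential theory: a smooth function of $(p,q)$ which is even in $q$ is also a smooth function of $(p,Y)\in\R\times\R^n$, where $q=|Y|$.

\begin{lemma}\label{lem:Regular}
For every band, the smooth function $\sigma/\sin q$ is positive, $ds$ vanishes nowhere, and $s_p>0$ on $\partial E^+$.
\end{lemma}

\begin{proof}
The first equation of \eqref{eqn:System} is a linear equation for $\sigma$ with bounded coefficient. The first assertion therefore follows from Hopf's boundary lemma.

By the maximum principle, $0<u<t$ in the interior of $E^+$. For $0<u_0<t$, the same principle shows that each component of $\{u>u_0\}$ contains the circle $q=\pi$, so that this set is connected. Likewise $\{u<u_0\}$ is connected. Around a critical point of a non-constant solution of an elliptic equation in the plane, these two sets would alternate in at least four sectors. This is impossible for disjoint connected open subsets of an annulus. Hence $du\neq0$ and $ds\neq0$ in the interior.

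Near $q=0$, write $u=q^3v$ and $\kappa=q^2\coth^2\sigma$. The functions $v\geq0$ and $\kappa>0$ are smooth and even in $q$. As functions on $\R\times\R^5$, they satisfy
\[
\Div(\kappa\nabla v)+3\,\frac{\kappa_q}{q}\,v=0 .
\]
The strong maximum principle gives $v>0$. Since $3v=\sigma_q^2s_p$ for $q=0$, we conclude that $s_p>0$ there. For $q=\pi$, apply the same argument to $t-u$.
\end{proof}

Bands solve a variational problem. Set $k(\xi)=\int_0^\xi\sqrt{1+\eta^2}\,d\eta$ and
\[
\mathcal E(t)=\inf_v\iint_Ak\bigl(|dv|\bigr)\,d\mathrm{vol}_m,
\]
where $v$ ranges over the Lipschitz functions on $A$ which are equal to $0$ near the end $z_2=0$ and to $t$ near the end $z_2=\pi$.

\begin{proposition}\label{prop:Calibration}
Let $F$ be a band with perimeter $P$ and flux $t$. Then $f$ is a homeomorphism from $E^+$ to a compact annulus $\Omega\subset A$, and is a diffeomorphism in the interior. On $\Omega$ we have $d(z,az)\leq P$. In addition,
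\begin{equation}\label{eqn:Support}
\mathcal E(t')\geq\mathcal E(t)+P\,(t'-t)\quad\text{for every }t'>0 .
\end{equation}
\end{proposition}

\begin{proof}
Because $f$ is even, it is a smooth function of the coordinates $(p,-\cos q)$ on $E^+$. By Equation~\ref{eqn:Frame}, its jacobian in these coordinates is
\[
\frac{\sinh\sigma}{\sin q\,\cosh^3\sigma}\,|\nabla s|^2,
\]
which is positive by Lemma~\ref{lem:Regular}. So $f$ is an orientation preserving immersion of a surface with boundary. The two boundary curves have direction $\theta$, arc length $s$ and geodesic curvature $\sigma_q/s_p$. This curvature is positive for $q=0$ and negative for $q=\pi$, which means that the boundary is strictly convex. Any two points of the universal covering of $E^+$ are therefore joined by a geodesic of the metric $f^*m$. By (G1), the lift of $f$ is injective and its image $\widetilde\Omega\subset\St$ is convex. This proves the first assertion.

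Each level set of $u$ in $E^+$ is a core circle, along which $\omega_0=0$ and $ds\neq0$. Its image has length $\oint ds/\cosh\sigma\leq P$, which proves the second assertion.

Now regard $s$ and $u$ as functions on $\widetilde\Omega$, and extend $u$ by the constants $0$ and $t$. Let $H$ be the closure of a component of $\St-\widetilde\Omega$, with its path metric $d_H$. A shortest path in $H$ between two points of $\partial H$ cannot leave $\partial H$, since it would then contain a geodesic arc contradicting the convexity of $\widetilde\Omega$. Thus $s$ is $1$--Lipschitz on $\partial H$ for $d_H$, and we can extend it to $H$ by
\[
s(z)=\inf_{z'\in\partial H}\bigl(s(z')+d_H(z',z)\bigr).
\]
We obtain a Lipschitz function on $\St$ with $s\circ a=s+P$, and with $|ds|\leq1$ outside $\widetilde\Omega$.

Almost everywhere on $A$, the rotation of $ds$ by a right angle for $m$ is a subgradient of the convex function $k(|\cdot|)$ at $du$. Indeed, on $\Omega$ these covectors are $\cosh\sigma\,\omega_0$ and $\sinh\sigma\,\omega_0$, and $k'(\sinh\sigma)=\cosh\sigma$. Outside $\Omega$, we have $du=0$ and $|ds|\leq1=k'(0)$. Consequently
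\[
k(|dv|)\,d\mathrm{vol}_m\geq k(|du|)\,d\mathrm{vol}_m+ds\wedge(dv-du)
\]
for each competitor $v$ for $\mathcal E(t')$. The last term integrates to $P(t'-t)$, and $u$ is a competitor for $\mathcal E(t)$. This proves Equation~\ref{eqn:Support}.
\end{proof}

\section{The main estimate}\label{sect:Estimate}

\begin{proposition}\label{prop:Compact}
A sequence of bands $F_j:E_j\to Z$ whose fluxes $t_j$ converge to some $t\in\left]0,\infty\right[$ has a subsequence which converges, with all derivatives, to a band of flux $t$.
\end{proposition}

The proof occupies this section. We begin with the bounds which do not involve a pointwise gradient.

\begin{lemma}\label{lem:Bounds}
The images of the $f_j$ lie in a fixed compact set $A_0\subset A$, and $P_j\geq\ell$. The quantities $P_j$, $\tau_j$, $\sup|\sigma_j|$ and $\iint_{E_j^+}|\nabla u_j|^2\,dp\,dq$ are bounded.
\end{lemma}

\begin{proof}
We omit the index $j$. Proposition~\ref{prop:Calibration} gives $\ell\leq P\leq\mathcal E(2t)/t$. It also gives $A_0$, because $d(z,az)$ is proper. By the Cauchy--Schwarz inequality and Equation~\ref{eqn:Energy},
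\[
\frac{\tau t^2}{\pi}\leq\iint_{E^+}|\nabla u|^2\,dp\,dq\leq Pt .
\]
It remains to bound $\sigma$. By Equation~\ref{eqn:Frame}, $*\lambda_0=\coth\sigma\,\omega_0$ and $*\omega_0=-\tanh\sigma\,\lambda_0$. Transported to $\Omega$, the equation $d{*d\sigma}=K\lambda_0\wedge\omega_0$ therefore reads
\[
\Div_m(M\nabla_m\sigma)=K,
\]
where $M$ is symmetric with eigenvalues $\coth\sigma$ and $\tanh\sigma$. This equation is uniformly elliptic on the set $\{\sigma>1\}$, which is relatively compact in the interior of $\Omega\subset A_0$. The maximum principle for equations in divergence form with bounded right hand side \cite[Theorem~8.16]{GT} bounds $\sup\sigma-1$ in terms of $A_0$ only.
\end{proof}

The system \eqref{eqn:System} degenerates where $\sigma=0$. The next lemma provides estimates which remain uniform at the boundary of the band, and also when $\sigma$ is small everywhere.

\begin{lemma}\label{lem:Local}
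Consider a family of smooth solutions $(f,\theta,\sigma,s)$ of Equations~\ref{eqn:Frame} and \ref{eqn:System} on a disk $D\subset\C$, with $f(D)\subset A_0$ and with $\sigma$, $\nabla\sigma$, $\nabla s$ uniformly bounded. Assume one of the following:
\begin{enumerate}
\item[(i)] $\sigma>0$ on $D$;
\item[(ii)] $D$ is centered on the real axis, $f$, $\theta$ and $s$ are even in $q$, and $\sigma$ is odd in $q$ and positive for $q>0$.
\end{enumerate}
Fix $w_1\in D$, with $\Imag w_1>0$ in the second case. Then $f$, $\theta$, $\nabla s$ and $\sigma/\sigma(w_1)$ are uniformly bounded, with all their derivatives, on compact subsets of $D$.
\end{lemma}

\begin{proof}
We treat (ii). Set $h=\sigma/q$ and $\widehat h=h/\sigma(w_1)$, and regard $f$, $\theta$, $s$, $h$ as functions of $(p,Y)\in\R\times\R^3$. In these variables, Equation~\ref{eqn:System} becomes
\[
\Delta\widehat h=\Bigl(K(f)\,\frac{\sinh\sigma}{\sigma\cosh^3\sigma}\,|\nabla s|^2\Bigr)\widehat h,\qquad
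\Div\Bigl(\widehat h^2\,\frac{\tanh^2\sigma}{\sigma^2}\,\nabla s\Bigr)=0 .
\]
The functions of $\sigma$ appearing here are smooth positive functions of $\sigma^2=|Y|^2h^2$. The coefficient in the first equation is bounded. By Harnack's inequality and interior estimates, $\widehat h$ is locally bounded in $C^{1,1/2}$ and locally bounded away from $0$. The second equation then bounds $s-s(w_1)$ in $C^{2,1/2}$.

For an even function $v$ we have $q\,{*dv}=v_p\,Y\cdot dY-(Y\cdot\nabla_Yv)\,dp$, and also $*d\sigma=q\,{*dh}-h\,dp$. Equation~\ref{eqn:Frame} therefore expresses the first derivatives of $(f,\theta)$ as smooth functions of $Y$, $f$, $\theta$, $h$, $\nabla h$ and $\nabla s$. If $\widehat h$ and $s-s(w_1)$ are locally bounded in $C^{n,1/2}$ with $n\geq1$, then so is $(f,\theta)$. Schauder estimates applied to the two equations then give bounds in $C^{n+1,1/2}$, and we conclude by induction.

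In Case (i), the same argument applies directly to $\sigma/\sigma(w_1)$ in dimension $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Compact}]
The point is to bound
\[
R_j=\max_{E_j}\bigl(|\nabla s_j|+|\nabla\sigma_j|\bigr).
\]
Suppose that $R_j\to\infty$ along a subsequence. Multiply the coordinate of $E_j$ by $R_j$. This preserves Equations~\ref{eqn:Frame} and \ref{eqn:System}, as well as all Dirichlet integrals. Now $E_j^+$ has height $\pi R_j$ and circumference $\tau_jR_j$, and $|\nabla s_j|+|\nabla\sigma_j|\leq1$.

Choose any points $w_j\in E_j^+$, and pass to a subsequence so that their distances to $\partial E_j^+$ either tend to infinity or converge. In the first case, move the origin to $w_j$ and set $\Pi=\C$. In the second case, move the origin to the nearest boundary point, rotate by $\pi$ if this point is on the upper boundary, and let $\Pi$ be the upper half-plane. Put $\delta_j=\sigma_j(i)$. By Lemma~\ref{lem:Local}, after a further extraction, $\delta_j$ tends to some $\delta\geq0$ and
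\[
\bigl(f_j,\ \theta_j,\ s_j-s_j(0),\ \sigma_j/\delta_j\bigr)\longrightarrow(f,\theta,s,\widehat\sigma)
\]
smoothly on compact subsets of $\C$. The limit of $\sigma_j$ is $\sigma=\delta\widehat\sigma$. The function $\widehat\sigma$ vanishes on $\partial\Pi$, and is positive on $\Pi$ by the maximum principle.

\begin{sublemma}\label{sub:Thin}
If $\delta=0$, then $s$ is constant.
\end{sublemma}

\begin{proof}[Proof of Sublemma~\ref{sub:Thin}]
In the limit, Equation~\ref{eqn:Frame} gives $\lambda_0=ds$ and $\omega_0=\psi_0=0$. Hence $f=\gamma(s)$ for a unit speed geodesic $\gamma$ of $A$. Dividing the two equations of \eqref{eqn:System} by $\delta_j$ and $\delta_j^2$, we get
\[
\Delta\widehat\sigma=K(\gamma(s))\,|\nabla s|^2\,\widehat\sigma,\qquad\Div(\widehat\sigma^2\nabla s)=0 .
\]
For every Jacobi field $J$ along $\gamma$, it follows that
\[
\Delta\bigl(\widehat\sigma\,J(s)\bigr)
=\widehat\sigma\,|\nabla s|^2\,(J''+KJ)+J'\,\bigl(2\nabla\widehat\sigma\cdot\nabla s+\widehat\sigma\Delta s\bigr)=0 .
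\]

We claim that there are two independent Jacobi fields $J_1$, $J_2$ which are positive on the interval $s(\Pi)$. If this interval is not $\R$, take fields vanishing at two distinct points outside of it. They have no other zeros, because there are no conjugate points. If $s(\Pi)=\R$, then $\gamma$ stays in $A_0$. It is therefore the axis $c$, and we take $J_-$ and $J_+$.

The functions $\widehat\sigma J_1(s)$ and $\widehat\sigma J_2(s)$ are positive and harmonic on $\Pi$, and vanish on $\partial\Pi$. They are both constant if $\Pi=\C$, and both multiples of $q$ if $\Pi$ is a half-plane. So $(J_1/J_2)(s)$ is constant. Since $J_1/J_2$ is strictly monotone, $s$ is constant.
\end{proof}

\begin{sublemma}\label{sub:Long}
The circumference $\tau_jR_j$ tends to infinity.
\end{sublemma}

\begin{proof}[Proof of Sublemma~\ref{sub:Long}]
Suppose that $\tau_jR_j\leq C$ along a subsequence. On each horizontal circle, $\partial_ps_j$ is at most $1$ and has integral $P_j\geq\ell$. It is therefore at least $\ell/2C$ on a set of length at least $\ell/2$. The set where $\partial_ps_j\geq\ell/2C$ in the middle third of $E_j^+$ thus has area tending to infinity. Because the integral of Equation~\ref{eqn:Energy} is bounded, this set contains a point $w_j$ with $\sigma_j(w_j)\to0$. For this choice of $w_j$ we have $\Pi=\C$, $\delta=0$ and $s_p(0)>0$, against Sublemma~\ref{sub:Thin}.
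\end{proof}

\begin{sublemma}\label{sub:Thick}
If $\delta>0$, then $s$ and $\sigma$ are constant.
\end{sublemma}

\begin{proof}[Proof of Sublemma~\ref{sub:Thick}]
Let $u$ be a primitive of $\tanh^2\sigma\,{*ds}$. By Sublemma~\ref{sub:Long}, each bounded subset of $\Pi$ embeds in $E_j^+$ for $j$ large. Lemma~\ref{lem:Bounds} then shows that $\iint_\Pi|\nabla u|^2<\infty$. If $o(\rho)$ is the oscillation of $u$ on $\Pi\cap\{|w|=\rho\}$, we have
\[
\int_1^\infty o(\rho)^2\,\frac{d\rho}{\rho}\leq2\pi\iint_\Pi|\nabla u|^2\,dp\,dq,
\]
so that $o(\rho)\to0$ along a sequence $\rho\to\infty$. Since $u$ satisfies the maximum principle in $\Pi$ and is constant on $\partial\Pi$, it is constant. Then $s$ is constant too. By Equation~\ref{eqn:System}, $\sigma$ is now a bounded harmonic function on $\C$, hence a constant.
\end{proof}

Take for $w_j$ a point where $|\nabla s_j|+|\nabla\sigma_j|=1$. In the limit, $s$ and $\sigma$ are not both constant. This contradicts Sublemma~\ref{sub:Thin} or Sublemma~\ref{sub:Thick}, and proves that $R_j$ is bounded.

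Return to the original coordinates. The period $\tau_j\geq P_j/R_j$ is bounded away from $0$, and is bounded above by Lemma~\ref{lem:Bounds}. By Lemma~\ref{lem:Local}, a subsequence of $(\tau_j,F_j)$ converges smoothly. The limit satisfies (B1) and (B2), has flux $t$, and has $\sigma\geq0$ on $E^+$. Since $t>0$, the function $\sigma$ is not identically $0$, and (B3) follows from the strong maximum principle.
\end{proof}

\section{Continuation of the normal form}\label{sect:Existence}

We now construct bands. In both constructions below, we start from a torus in $T^1_\C A$ and slide it along the complex geodesic flow until its base points become real.

\begin{lemma}\label{lem:Small}
For every small $I>0$, there is a band with flux $\pi I$ and perimeter $N(I)$.
\end{lemma}

\begin{proof}
Let $(\xi,\nu)$ be Fermi coordinates along $c$, where $\xi=r$ on $c$ and $\nu$ is the signed distance to $c$. Let $\eta$ be the angle from $\partial_\xi$ to a unit vector. These are analytic functions of the coordinates $(x,y,r)$ of Section~\ref{sect:Moser}, and
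\[
\xi=r+O_1,\qquad\nu=xJ_-(r)+yJ_+(r)+O_2,\qquad\eta=xJ_-'(r)+yJ_+'(r)+O_2,
\]
where $O_n$ vanishes to order $n$ in $(x,y)$. Extend them holomorphically. The base point of a complex vector is real exactly when $\xi$ and $\nu$ are real, and in this case $\Imag\vartheta=\Imag\eta$.

Let $I=\varepsilon^2$, and substitute
\[
x=-\varepsilon\e^{w},\qquad y=-\varepsilon\e^{-w},\qquad r=T_1+iT_2\sin q,
\]
with real unknowns $T_1$ and $T_2$. The functions $\Imag\xi$ and $\Imag\nu$ are odd and $2\pi$--periodic in $q$, and the second vanishes for $\varepsilon=0$. Therefore
\[
\Phi_1=\frac{\Imag\xi}{\sin q},\qquad\Phi_2=\frac{\Imag\nu}{\varepsilon\sin q}
\]
are smooth functions of $(w,\varepsilon,T_1,T_2)$ which are even in $q$. For $\varepsilon=0$ we have $\Phi_1=T_2$ and, if in addition $T_2=0$,
\[
\Phi_2=\e^{-p}J_+(T_1)-\e^pJ_-(T_1).
\]
This vanishes at the unique point $T_1=r_0(p)$ where $J_+/J_-=\e^{2p}$, and its derivative there is $\e^{-p}/J_->0$. For $|p|\leq2\Lambda(0)$ and $\varepsilon$ small, the implicit function theorem gives a unique solution of $\Phi_1=\Phi_2=0$ near $(r_0(p),0)$. This defines a function $r(w)$ with $r(\overline w)=\overline{r(w)}$.

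The transformation $a$ preserves real base points, and $r_0(p+\Lambda(0))=r_0(p)+\ell$. By uniqueness and by Equations~\ref{eqn:NormalForm} and \ref{eqn:Time},
\[
r\bigl(w+\Lambda(I)\bigr)=r(w)+N(I)-I\Lambda(I).
\]
We thus obtain a map $F:E\to Z$, with $\tau=\Lambda(I)$, which satisfies (B1). The forms $\omega$ and $\psi$ vanish on $X=\partial_r$, so they are combinations of $dx$ and $dy$. This gives (B2). As $\varepsilon\to0$, the ratio $\sigma/(\varepsilon\sin q)$ tends uniformly to $\e^{-p}J_+'(r_0)-\e^pJ_-'(r_0)>0$, which gives (B3). Finally, $F^*\lambda=dr+I\,dw$, so that the flux is $\pi I$ and the perimeter is $N(I)$.
\end{proof}

\begin{lemma}\label{lem:Deform}
Let $F:E\to Z$ be a band with perimeter $P$ and flux $t$. There are real analytic functions $P(\varepsilon)=P+\tau\varepsilon+O(\varepsilon^2)$ and $t(\varepsilon)=t+\pi\varepsilon+O(\varepsilon^2)$ which, for each small real $\varepsilon$, are the perimeter and the flux of a band.
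\end{lemma}

\begin{proof}
Write $F^*\omega=\alpha_1\,dw$ and $F^*\psi=\alpha_2\,dw$. By Lemma~\ref{lem:Regular}, $\alpha_1\neq0$ where $\sigma\neq0$, and $\alpha_2\neq0$ where $\sigma=0$. We can therefore define a vector field along $F$ by
\[
\mathbf n=\frac{\overline\alpha_1V-\overline\alpha_2X^\perp}{|\alpha_1|^2+|\alpha_2|^2}.
\]
It satisfies $\mathbf n(\overline w)=\overline{\mathbf n(w)}$ and $d\lambda(\mathbf n,dF)=dw$.

For a small function $\chi\in C^{2,1/2}(E,\C)$, form the map $F+\chi\mathbf n:E\to T^1_\C A$ in the coordinates $(z_1,z_2,\vartheta)$. The operator
\[
\chi\longmapsto(F+\chi\mathbf n)^*d\lambda
\]
is holomorphic, with values in the complex $2$--forms of class $C^{1,1/2}$ and of integral $0$. It vanishes at $0$ and, by Cartan's formula, its differential there is $\chi\mapsto d(\chi\,dw)$. This is the $\overline\partial$--operator of the torus. It is onto the forms of integral $0$, and its kernel consists of the constants. By the implicit function theorem, for each small $\varepsilon\in\C$ there is a unique small $\chi_\varepsilon$ with mean value $\varepsilon$ such that $F_\varepsilon=F+\chi_\varepsilon\mathbf n$ satisfies $F_\varepsilon^*d\lambda=0$. Moreover $\chi_\varepsilon=\varepsilon+O(\varepsilon^2)$ depends holomorphically on $\varepsilon$, and is smooth by elliptic regularity.

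Let $P(\varepsilon)$ and $2i\,t(\varepsilon)$ be the periods of the closed form $F_\varepsilon^*\lambda$ along $[0,\tau]$ and $[0,2\pi i]$. They are holomorphic in $\varepsilon$, and their derivatives at $0$ are the periods $\tau$ and $2\pi i$ of $dw$.

From now on $\varepsilon$ is real. By uniqueness, $F_\varepsilon(\overline w)=\overline{F_\varepsilon(w)}$. Set $T=T_1+iT_2\sin q$ with $T_1$, $T_2$ real. The imaginary part of the base point of $\varphi_T(F_\varepsilon(w))$ is odd in $q$, so it can be written as $\Phi\sin q$ with $\Phi$ smooth, even in $q$ and valued in $\R^2$. Along $F$, the field $X$ projects to $\cosh\sigma\,e_1+i\sinh\sigma\,e_2$, where $(e_1,e_2)$ is the orthonormal frame of angle $\theta$. At $\varepsilon=T_1=T_2=0$ we therefore have $\Phi=0$ and
\[
\frac{\partial\Phi}{\partial T_1}=\frac{\sinh\sigma}{\sin q}\,e_2,\qquad
\frac{\partial\Phi}{\partial T_2}=\cosh\sigma\,e_1 .
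\]
These vectors are independent by Lemma~\ref{lem:Regular}. We can consequently solve $\Phi=0$ by smooth even functions $T_1(w)$, $T_2(w)$. This gives a symmetric map $F'=\varphi_T\circ F_\varepsilon:E\to Z$, which is $C^1$--close to $F$. In particular $F'$ satisfies (B3).

The form $F'^*\lambda=F_\varepsilon^*\lambda+dT$ is closed and has the same periods as $F_\varepsilon^*\lambda$. By Equation~\ref{eqn:Structure}, $F'^*\omega$ and $F'^*\psi$ then span a smooth field of complex lines close to $\C\,dw$. This field defines a new complex structure on $E$, for which $w\mapsto\overline w$ is still antiholomorphic. Uniformize the annulus $E^+$ for this structure, and extend the uniformization to $E$ by reflection. In the new coordinate, $F'$ is a band.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Slope}]
The set of fluxes of bands is non-empty by Lemma~\ref{lem:Small}, open by Lemma~\ref{lem:Deform}, and closed in $\left]0,\infty\right[$ by Proposition~\ref{prop:Compact}. Every $t>0$ is therefore a flux.

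By Equation~\ref{eqn:Support}, the graph of $\mathcal E$ has a supporting line at each point, so $\mathcal E$ is convex. By Lemma~\ref{lem:Deform}, the slope of this line can locally be chosen to be an analytic function of $t$. It follows that $\mathcal E$ is analytic on $\left]0,\infty\right[$, and that each band has perimeter $\mathcal E'(t)$. Lemma~\ref{lem:Small} now shows that
\[
N(I)=\mathcal E'(\pi I)
\]
for small $I>0$. The right hand side is the required extension.

We have $\frac12\xi^2\leq k(\xi)\leq\xi+\frac12\xi^2$. The infimum of the Dirichlet integrals of the competitors for $\mathcal E(1)$ is conformally invariant, and is equal to $\widehat\ell/\pi$. For each such competitor $v$,
\[
\frac{\widehat\ell}{2\pi}\,t^2\leq\mathcal E(t)\leq t\iint_A|dv|\,d\mathrm{vol}_m+\frac{t^2}2\iint_A|dv|^2\,d\mathrm{vol}_m .
\]
Hence $\mathcal E(t)/t^2$ tends to $\widehat\ell/2\pi$. By convexity $\mathcal E'(t)/t$ tends to $\widehat\ell/\pi$, and so $N(I)/I$ tends to $\widehat\ell$.
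\end{proof}

\section{Asymptotics of lengths}\label{sect:Lengths}

We now extract $N_a$ from the Liouville current. The first step is to recognize the non-degenerate elements.

\begin{lemma}\label{lem:Detect}
If $L_{m_1}=L_{m_2}$ and if $a$ is non-degenerate for $m_1$, then it is non-degenerate for $m_2$.
\end{lemma}

\begin{proof}
Take $U$ as in Section~\ref{sect:Moser} for $m_1$, and set $U_n=\bigcap_{|j|\leq n}a^jU$. By Equation~\ref{eqn:NormalForm}, $L_{m_1}(U_n)=O(\e^{-n\Lambda(0)})$. Suppose that $a$ is degenerate for $m_2$. At an $m_2$--axis, both eigenvalues are then equal to $1$. For each $\varepsilon>0$, there is consequently a chart around this axis in which $a$ and $a^{-1}$ are $\e^\varepsilon$--Lipschitz. The set $\partial_{m_2}^{-1}(U_n)$ contains a disk of radius comparable to $\e^{-n\varepsilon}$, so that $L_{m_2}(U_n)\geq C_\varepsilon\e^{-2n\varepsilon}$ with $C_\varepsilon>0$. This is a contradiction for $2\varepsilon<\Lambda(0)$.
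\end{proof}

Say that $b\in\Gamma$ is \emph{adapted} to $a$ if $b^{-1}a^-$ and $ba^+$ belong to the same component of $\partial_\infty\St-\{a^-,a^+\}$. Every $b\neq1$ is adapted to some conjugate of any given $a\neq1$. Indeed, it suffices that the two fixed points of this conjugate lie in an interval which is disjoint from its images under $b$ and $b^{-1}$. In particular, each $a\neq1$ admits an adapted element.

By a \emph{Puiseux series} we mean a convergent power series in $I^{1/d}$, for some integer $d\geq1$.

\begin{proposition}\label{prop:Lengths}
Let $a$ be non-degenerate for $m$, and let $b$ be adapted to $a$. Every infinite set of positive integers contains an infinite subset $\mathcal N$ with the following properties.
\begin{enumerate}
\item[(i)] For $n\in\mathcal N$, the element $a^nb$ is non-degenerate.
\item[(ii)] There is a Puiseux series $B$ such that, for $n\in\mathcal N$,
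\[
\ell_m(a^nb)=\min_{0<I\leq n^{-2}}\bigl(nN_a(I)+I\log I+B(I)\bigr),
\]
and the minimum is attained at a point $I_n=O(\e^{-n\Lambda(0)/2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma_n$ be an axis of $a^nb$. Its end points tend to $b^{-1}a^-$ and $a^+$. By (G2), we can assume that $\gamma_n$ converges to a geodesic $\gamma$ joining these points. Then $b\gamma$ goes from $a^-$ to $ba^+$, and both $a^{-j}\gamma$ and $a^jb\gamma$ belong to $\partial_m^{-1}(U)$ for $j$ large. Replacing $b$ by $a^jba^j$ and $n$ by $n-2j$ conjugates $a^nb$, and modifies the statement only by adding a multiple of $N$ to $B$. We can therefore assume that $\gamma$ and $b\gamma$ are in $\partial_m^{-1}(U)$. By Lemma~\ref{lem:Separatrix},
\[
\gamma=(x_0,0),\qquad b\gamma=(0,y_0),
\]
and $x_0y_0>0$ because $b$ is adapted to $a$.

Near $\gamma$, consider the analytic functions
\[
I=xy,\qquad I^b=I\circ b,\qquad Q=x\cdot(y\circ b)>0,\qquad\beta=r\circ b-r .
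\]
The last one is constant along each geodesic, and so is a function on $G_m$. For $n$ large, $b\gamma_n$ and $a^nb\gamma_n=\gamma_n$ are in $\partial_m^{-1}(U)$. The same then holds for all $a^ib\gamma_n$ with $0\leq i\leq n$, since $aU^+\subset U^+$ and $a^{-1}U^-\subset U^-$. Iterating Equation~\ref{eqn:NormalForm}, we find that near $\gamma_n$
\begin{equation}\label{eqn:Return}
I\circ a^nb=I^b,\qquad\frac{x\circ a^nb}{x}=\frac{I^b}{Q}\,\e^{n\Lambda(I^b)} .
\end{equation}
In particular $\gamma_n$ belongs to the set $\mathcal C=\{I=I^b\}$, and $I_n=I(\gamma_n)$ satisfies
\begin{equation}\label{eqn:Fixed}
I_n=Q(\gamma_n)\,\e^{-n\Lambda(I_n)} .
\end{equation}
Thus $I_n>0$ and $I_n=O(\e^{-n\Lambda(0)/2})$. By Equation~\ref{eqn:Time},
\begin{equation}\label{eqn:Length}
\ell_m(a^nb)=n\bigl(N(I_n)-I_n\Lambda(I_n)\bigr)+\beta(\gamma_n).
\end{equation}

We claim that $d(I-I^b)\neq0$ at $\gamma$, even if the curves $I=0$ and $I^b=0$ are tangent there. Let $J$ be a Jacobi field along $\gamma$ with $J=0$ and $J'=1$ at some point. By Equation~\ref{eqn:Wronskian} and Lemma~\ref{lem:Separatrix},
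\[
dy(J)=d\lambda(J,\partial_x)>0,\qquad dx(b_*J)=d\lambda(\partial_y,b_*J)<0 .
\]
Hence $dI(J)=x_0\,dy(J)$ and $dI^b(J)=y_0\,dx(b_*J)$ have opposite signs, which proves the claim.

Near $\gamma$, the set $\mathcal C$ is therefore an analytic arc. Passing to a subsequence, we can assume that all $\gamma_n$ lie on the same side of $\gamma$ in $\mathcal C$. On this half-arc, $I$ is analytic and not identically $0$. After shortening the half-arc, we can use $I>0$ as a parameter on it, and $Q$ and $\beta$ become Puiseux series. Because $b^*\lambda=\lambda$, we have along the half-arc
\[
d\beta=y\,dx-b^*(y\,dx)=I\,d\log Q-dI .
\]
Set $B=\beta-I\log Q$ and $W_n=nN+I\log I+B$. Then
\[
W_n'=n\Lambda+\log I-\log Q,\qquad I\,W_n''=1+O(nI)+O(I^{1/d}).
\]
For $n$ large, $W_n''>0$ on $\left]0,n^{-2}\right]$. By Equations~\ref{eqn:Fixed} and \ref{eqn:Length}, $W_n'(I_n)=0$ and $W_n(I_n)=\ell_m(a^nb)$. This proves (ii).

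Finally, consider a tangent vector at $\gamma_n$ which is fixed by the differential of $a^nb$. By the first formula of \eqref{eqn:Return}, it is tangent to $\mathcal C$. By the second, the function $W_n'$ on $\mathcal C$ has derivative $0$ along it. Since $W_n''(I_n)>0$, the vector is $0$. This proves (i).
\end{proof}

\begin{proposition}\label{prop:SameForm}
Suppose that $\ell_{m_1}=\ell_{m_2}$ and that $a$ is non-degenerate for both metrics. Then $a$ has the same germ $N_a$ for $m_1$ and $m_2$, and consequently $\ell_{\widehat m_1}(a)=\ell_{\widehat m_2}(a)$.
\end{proposition}

\begin{proof}
Let $N_1$ and $N_2$ be the two germs, and let $b$ be adapted to $a$. Apply Proposition~\ref{prop:Lengths} successively to the two metrics, to obtain Puiseux series $B_1$, $B_2$ and a common infinite set $\mathcal N$. For $n\in\mathcal N$, the two minima are equal. The function
\[
n(N_1-N_2)+(B_1-B_2)
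\]
is therefore $\leq0$ at the minimizing point for $m_1$, and $\geq0$ at the minimizing point for $m_2$. It vanishes at some intermediate point $I_n^*>0$, which is exponentially small in $n$.

If $N_1\neq N_2$, the quotient $(B_2-B_1)/(N_1-N_2)$ takes the value $n$ at $I_n^*$ for $n$ large. As $I\to0$, this quotient is asymptotic to $CI^\alpha$ for some $C\neq0$ and some rational $\alpha$. It is unbounded, so $\alpha<0$. But its value at $I_n^*$ then grows exponentially with $n$, a contradiction. Hence $N_1=N_2$, and the last assertion follows from Theorem~\ref{thm:Slope}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The geodesic flow of $m_1$ has positive topological entropy, since $\Gamma$ has exponential growth \cite{Man}. A smooth flow without fixed points and with positive entropy on a closed $3$--manifold has a hyperbolic closed orbit. This is Katok's theorem \cite{Kat80}; see \cite{LS} for flows. So $\Gamma$ contains an element which is non-degenerate for $m_1$.

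Let $b\neq1$ be an arbitrary element of $\Gamma$. Conjugating, we find an element $a$ which is non-degenerate for $m_1$ and to which $b$ is adapted. By Proposition~\ref{prop:Lengths}, $a^nb$ is non-degenerate for $m_1$ for infinitely many $n$. Lemma~\ref{lem:Detect} and Proposition~\ref{prop:SameForm} show that $\widehat m_1$ and $\widehat m_2$ assign the same length to $a$, and to each of these $a^nb$.

Let $\rho_1,\rho_2:\Gamma\to\mathrm{PSL}_2(\R)$ be the holonomies of $\widehat m_1$ and $\widehat m_2$. We can assume that $\rho_1(a)=\rho_2(a)$ is diagonal, with entries $\mu^{\pm1}$ and $\mu>1$. Then
\[
\operatorname{tr}^2\rho_1(a^nb)-\operatorname{tr}^2\rho_2(a^nb)=C_1\mu^{2n}+C_2+C_3\mu^{-2n}
\]
for constants $C_i$ independent of $n$. This vanishes for infinitely many $n$, and hence also for $n=0$. Thus $\widehat m_1$ and $\widehat m_2$ have the same marked length spectrum, and define the same point of Teichm\"uller space. After an isotopy, we can therefore write $m_2=h^2m_1$ for a smooth function $h>0$.

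We finish with the argument of \cite{Kat88}, which we recall in the form needed here. Let $d_1$, $d_2$ be the two distances on $\St$, and fix $O\in\St$. Let $e_0=1$, and choose $e_1,e_2\in\Gamma$ with no common fixed point at infinity. If $b_nO\to\xi$ and $b_n^{-1}O\to\eta$ in $\partial_\infty\St$, then $e_i^{-1}\eta\neq\xi$ for some $i$, and the fixed points of $b_ne_i$ tend to these two distinct points. By (G2), there is consequently a ball such that, for each $b\in\Gamma$, one of the $be_i$ has an $m_1$--axis meeting this ball. For this $i$,
\[
d_2(O,be_iO)\geq\ell_{m_2}(be_i)=\ell_{m_1}(be_i)\geq d_1(O,be_iO)-C .
\]
Since $S$ is compact, $d_2\geq d_1-C'$ on $\St\times\St$.

The integral of $h$ along an $m_1$--geodesic arc of length $T$ is thus at least $T-C'$. Averaging with respect to the Liouville measure of $m_1$ and letting $T$ tend to infinity gives
\[
\iint_Sh\,d\mathrm{vol}_{m_1}\geq\iint_Sd\mathrm{vol}_{m_1}.
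\]
Exchanging the two metrics gives $\iint_Sh\,d\mathrm{vol}_{m_1}\geq\iint_Sh^2\,d\mathrm{vol}_{m_1}$. Adding these inequalities, we get $\iint_S(h-1)^2\,d\mathrm{vol}_{m_1}\leq0$. Therefore $h=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Open}]
Let $m$ be a complete analytic metric on $S'$ with $K\leq-1$, and use the circle at infinity of this metric. Properties (G1)--(G3) hold. Each $a$ with $\ell_m(a)>0$ has a unique axis and is non-degenerate, and $d(z,az)$ is proper on the corresponding annulus. By the Ahlfors--Schwarz lemma $\widehat m\geq m$, so that $\ell_{\widehat m}(a)>0$. Nothing else was used in Sections~\ref{sect:Moser}--\ref{sect:Existence} or in Proposition~\ref{prop:Lengths}, which therefore apply to $m$.

Now let $m_1$, $m_2$ be the two metrics, and let $\ell_{m_1}(a)>0$. To apply the proof of Proposition~\ref{prop:SameForm}, we need an element which is adapted to $a$ for both. The action of $\pi_1(S')$ is non-elementary, so $a$ has a conjugate $a'$ whose $m_1$--axis is disjoint from that of $a$. Their $m_2$--axes are also disjoint. Indeed, if they crossed, any two curves invariant under $a$ and $a'$ respectively would meet. By discreteness, $a$ and $a'$ share no fixed point at infinity. A high power of $a'$ is then adapted to $a$ for both metrics.

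Hence $\ell_{\widehat m_1}(a)=\ell_{\widehat m_2}(a)$ whenever $\ell_{m_1}(a)>0$. Given any $b$, choose such an $a$ with $ba^+\neq a^-$. Then $\ell_{m_1}(a^nb)>0$ for $n$ large, and the trace computation above gives $\operatorname{tr}^2\rho_1(b)=\operatorname{tr}^2\rho_2(b)$. The holonomies of $\widehat m_1$ and $\widehat m_2$ are non-elementary and have the same squared traces, so they are conjugate by an isometry of the hyperbolic plane. This isometry induces the required conformal diffeomorphism.
\end{proof}

\end{document}
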